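\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\def\<{\langle}
\def\>{\rangle}
\def\d{{\rm d}}
\def\div{{\rm div}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\G{\mathcal{G}}
\def\A{\mathcal{A}}
\def\eps{\varepsilon}

\begin{document}

\title{Scaling limit of stochastic Boltzmann equations with transport noises, and global solutions for large data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cutoff Boltzmann equation on the 3D torus, with a smooth incompressible transport noise in the space variable and initial data of arbitrary size. When the noise is moved to high modes at fixed intensity, the life span of the unique bounded solution tends to infinity in probability. Its velocity averages converge to those of a deterministic Boltzmann equation with spatial diffusion, which we prove to be globally well posed. For kinetic exponents $0\le\gamma<1$ any positive intensity is allowed; for hard spheres we need an intensity above a threshold depending on the datum. It follows that, for $\gamma<1$, a noise of arbitrarily small total variance, whose frequency is updated at integer times, gives a unique global bounded solution with high probability.
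\end{abstract}

\section{Introduction}

Let $\T^3=\R^3/\Z^3$. For $k\in\Z^3\setminus\{0\}$, choose an orthonormal basis $q_{k,1},q_{k,2}$ of $k^\perp$ and set
$$\sigma_{k,i}(x)=q_{k,i}\,e_k(x),\quad x\in\T^3,\ i=1,2,$$
where $\{e_k\}$ is the real trigonometric basis recalled in Section \ref{sec2}. These vector fields are smooth and divergence free.

The density $f(t,x,v)$ of a dilute gas obeys the Boltzmann equation
\begin{equation}\label{BE}
\partial_tf+v\cdot\nabla_xf=Q(f,f),\quad (x,v)\in\T^3\times\R^3.
\end{equation}
For general large data one has the renormalized solutions of DiPerna and Lions \cite{DL}. To our knowledge, it is still unknown whether a bounded datum with Gaussian tails gives rise to a global bounded solution. Such solutions have been constructed under a smallness condition: near a Maxwellian \cite{Uka,Guo}, near vacuum in the whole space \cite{IS}, near a spatially homogeneous state \cite{AEP}, and for data of large amplitude but small relative entropy \cite{DHWY}. For large data they are known when the collisions are delocalized in space \cite{Mor,Pov}. It is natural to ask whether a conservative noise can give large data well posedness with the true, local collision operator. Punshon-Smith and Smith \cite{PS} studied \eqref{BE} with a transport noise in the velocity variable. They constructed renormalized martingale solutions, without uniqueness or boundedness. We are not aware of a positive answer for any noise of transport type.

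In fluid dynamics there is a method for such questions. Galeati \cite{Gal} for linear equations, and Flandoli, Galeati and Luo \cite{FGL} for the 2D Euler equations, spread a transport noise over more and more modes while keeping its It\^o--Stratonovich corrector fixed. The martingale part then vanishes, and the corrector survives as a Laplacian.This idea was used in \cite{FL} to suppress blow-up, with high probability, in the 3D Navier--Stokes equations in vorticity form. See \cite{FGL2} for other parabolic equations, \cite{Agr} for the velocity form, and \cite{ABL,JR} for Lie transport and pseudo-transport noises. In the results on blow-up the equation typically has a dissipative term which gives compactness, and the intensity of the noise is large, so that the limit equation has a large viscosity.

We apply the idea of \cite{Gal,FGL} to \eqref{BE}, which has no smoothing term. Given $\kappa>0$, consider
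\begin{equation}\label{SBE}
\d f+v\cdot\nabla_xf\,\d t+\eps_N\sum_{k\in\Lambda_N}\sum_{i=1}^2\sigma_{k,i}\cdot\nabla_xf\circ\d W^{k,i}=Q(f,f)\,\d t,
\end{equation}
where the $W^{k,i}$ are independent standard Brownian motions and
$$\Lambda_N=\{k\in\Z^3:0<|k|\le N\},\qquad \eps_N=(3\kappa/\#\Lambda_N)^{1/2}.$$
The noise moves all the molecules at a point $x$ by the same displacement, and does not change their velocities. It preserves mass, momentum and energy, and it leaves the H-functional and the global Maxwellians unchanged. The expected limit as $N\to\infty$ is
\begin{equation}\label{DBE}
\partial_t\bar f+v\cdot\nabla_x\bar f=\kappa\Delta_x\bar f+Q(\bar f,\bar f).
\end{equation}
An equation of this form was proposed as a model in \cite{Abr}.

We prove that the life span of the bounded solution of \eqref{SBE} tends to infinity in probability as $N\to\infty$. For Maxwellian molecules and cutoff hard potentials with exponent $\gamma<1$, this holds for every continuous datum with Gaussian tails and for \emph{every} $\kappa>0$. For hard spheres it holds for $\kappa$ above a threshold which does not depend on the time horizon. If $N$ is updated at integer times, we obtain solutions on the whole half line. For $\gamma<1$, the displacement due to the noise can then be made as small as we wish, uniformly in time.

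The proof has three parts. First, \eqref{DBE} is globally well posed for large data. The point is that all velocities diffuse at the same rate, so the macroscopic density solves a heat equation whose flux is controlled by the energy. For $\gamma<1$ this control is subcritical.

Second, the solutions of \eqref{SBE} have no compactness in $x$, and we must average in $v$ instead. We show that two molecules with different velocities separate under the noise, with a heat kernel bound uniform in $N$. This gives exactly the gain of integrability needed for a quadratic nonlinearity. Third, for fixed $N$, a pathwise argument turns the resulting $L^p$ bound into an $L^\infty$ bound.

Several tools are borrowed. Averaging in velocity goes back to \cite{GLPS}, its use to gain integrability to \cite{CP}, and we change variables from velocity to position as in \cite{Guo}. The collision estimates rest on Carleman's representation \cite{Car}. The treatment of tails follows the ideas of \cite{Pov,Bob,GPV}, with the partial sums of \cite{ACGM}. The heat kernel bound uses Nash's method \cite{Nash}; weighted inequalities were applied to two-point motions in \cite{Row}.

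Section \ref{sec2} contains the statements. Section \ref{sec3} is about local solutions, Section \ref{sec4} about the limit equation, and Section \ref{sec5} about the two-point motion. The scaling limit is proved in Section \ref{sec6}. In Section \ref{sec7} we deduce global existence and describe what remains open.

\section{Functional setting and main results}\label{sec2}

We write $\<v\>=(1+|v|^2)^{1/2}$, and $\|\cdot\|_p$ for the $L^p$ norm in the variables that remain free. For $k\ge0$ and $1\le p\le\infty$, let
$$|f|_{k,p}=\int_{\R^3}\<v\>^k\|f(\cdot,v)\|_{L^p(\T^3)}\,\d v .$$
We denote by $\G$ the set of nonnegative continuous functions on $\T^3\times\R^3$ that are bounded by $Ce^{-a|v|^2}$ for some $C,a>0$. We call this a Gaussian bound.

The collision operator is $Q(f,f)=Q^+(f,f)-\nu(f)f$, where
$$Q^+(g,h)(v)=\int_{\R^3}\!\int_{S^2}B\,g(v')h(v_*')\,\d\omega\,\d v_*,\qquad
\nu(h)(v)=\int_{\R^3}\!\int_{S^2}B\,h(v_*)\,\d\omega\,\d v_*.$$
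Here, with $u=v_*-v$, we have $v'=v+(u\cdot\omega)\omega$, $v_*'=v_*-(u\cdot\omega)\omega$ and
\begin{equation}\label{kernel}
B=|u|^\gamma\, b(u\cdot\omega/|u|),\qquad 0\le\gamma\le1,\qquad 0\le b(\mu)\le C|\mu|.
\end{equation}
The function $b$ is measurable, even and not a.e.\ zero. This is Grad's cutoff assumption. Hard spheres correspond to $\gamma=1$ and $b(\mu)=|\mu|$.

Let $e_k=\sqrt2\cos(2\pi k\cdot x)$ if the first nonzero coordinate of $k$ is positive, and $e_k=\sqrt2\sin(2\pi k\cdot x)$ otherwise. The covariance of the noise is
$$C_N(z)=\eps_N^2\sum_{k,i}\sigma_{k,i}(x+z)\otimes\sigma_{k,i}(x)=\eps_N^2\sum_{k\in\Lambda_N}\Big(I-\frac{k\otimes k}{|k|^2}\Big)\cos(2\pi k\cdot z).$$
The symmetries of $\Lambda_N$ and Parseval's identity give
\begin{equation}\label{cov}
C_N(0)=2\kappa I,\qquad \|C_N\|_2\le C\kappa\,(\#\Lambda_N)^{-1/2}\to0 .
\end{equation}

Let $\varphi^v_{s,t}$ be the stochastic flow on $\R^3$ of
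$$\d X=v\,\d t+\eps_N\sum_{k,i}\sigma_{k,i}(X)\circ\d W^{k,i}.$$
Since $\sigma_{k,i}\cdot\nabla\sigma_{k,i}=0$, the It\^o and Stratonovich forms of this equation agree. We use the following facts from \cite[Chapter 4]{Kun}. Almost surely, the maps $\varphi^v_{s,t}$ induce measure preserving diffeomorphisms of $\T^3$. They are smooth in $(x,v)$, with derivatives continuous in $(s,t,x,v)$. The backward characteristic
$$Y_{s,t}(x,v)=(\varphi^v_{s,t})^{-1}(x)$$
depends only on the increments of $W$ in $[s,t]$. For fixed $t$, the process $\tau\mapsto Y_{t-\tau,t}(x,v)$ solves the same equation with reversed signs, driven by $W_t-W_{t-\tau}$. By \eqref{cov}, it has the law of $x-\tau v+\sqrt{2\kappa}\,\beta_\tau$, with $\beta$ a standard Brownian motion.

\begin{definition}
A solution of \eqref{SBE} on $[0,t_1]$ is a nonnegative continuous function $f$, with a Gaussian bound uniform on $[0,t_1]$, such that for all $(t,x,v)$,
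$$f(t,x,v)=f_0(Y_{0,t}(x,v),v)+\int_0^tQ(f,f)(s,Y_{s,t}(x,v),v)\,\d s.$$
Solutions of \eqref{DBE} are defined in the same way, by Duhamel's formula for $P_\tau=e^{\tau(\kappa\Delta_x-v\cdot\nabla_x)}$. A global solution is a solution on every compact interval.
\end{definition}

The first notion is pathwise, and the Gaussian bound may be random. Integrating in $x$ shows that solutions of both equations conserve mass, momentum and energy. By Lemma \ref{lem-local} below, for each $f_0\in\G$ the equation \eqref{SBE} has a unique maximal solution. It is adapted, and we denote its life span by $T_N\in(0,\infty]$.

Our assumption on the intensity is
\begin{equation}\label{H}
\gamma<1\ \text{ and }\ \kappa>0,\qquad\text{or}\qquad\gamma=1\ \text{ and }\ \kappa>K\big(|f_0|_{0,\infty}|f_0|_{2,1}\big)^{1/2},
\end{equation}
where $K$ depends only on $b$ and is fixed in Lemma \ref{lem-density}. We begin with the limit equation.

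\begin{theorem}\label{thm-limit}
Let $f_0\in\G$ and assume \eqref{H}. Then \eqref{DBE} has a unique global solution $\bar f$ with datum $f_0$.
\end{theorem}

Our main result is the following scaling limit.

\begin{theorem}\label{thm-main}
Let $f_0\in\G$ and assume \eqref{H}. Suppose that $f_0^N\in\G$ have a common Gaussian bound and converge uniformly to $f_0$. Let $f^N$ be the maximal solution of \eqref{SBE} with datum $f_0^N$. Then, for every $T>0$,
$$\lim_{N\to\infty}\P(T_N>T)=1.$$
Moreover, for every measurable $\phi(v)$ of polynomial growth, $\int\phi f^N\,\d v$ converges to $\int\phi\bar f\,\d v$ in $L^2((0,T)\times\T^3)$, in probability.
\end{theorem}

Next we allow the parameters of the noise to change at integer times.

\begin{theorem}\label{thm-global}
Let $\gamma<1$, $f_0\in\G$ and $\epsilon>0$, and let $\{\kappa_n\}_{n\ge0}$ be any positive numbers. There are deterministic integers $\{N_n\}_{n\ge0}$ such that \eqref{SBE}, with $(\kappa,N)=(\kappa_n,N_n)$ on $[n,n+1)$, has a unique global solution with probability at least $1-\epsilon$. For $\gamma=1$ the same holds for a suitable deterministic sequence $\{\kappa_n\}$.
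\end{theorem}

\begin{remark}
\begin{itemize}
\item[\rm(i)] In Theorem \ref{thm-global} each characteristic satisfies $\E\sup_{t\ge0}|X_t-X_0-tv|^2\le24\sum_n\kappa_n$, by Doob's inequality. For $\gamma<1$ this can be made arbitrarily small, whatever the size of $f_0$.
\item[\rm(ii)] Since the data may vary in Theorem \ref{thm-main}, the convergence $\P(T_N>T)\to1$ is uniform on any set of data which has a common Gaussian bound, is compact for uniform convergence, and satisfies \eqref{H}.
\end{itemize}
\end{remark}

\section{Local solutions to \eqref{SBE}}\label{sec3}

In this section we construct local solutions and prove a continuation criterion. We first collect the estimates on the collision operator.

\begin{lemma}\label{lem-coll}
Let $w=e^{a|v|^2}$, with $a$ in a compact subset of $(0,\infty)$. For functions $g,h$ of $v$,
\begin{align}
w|Q^+(g,h)|+w|g\,\nu(h)|&\le C\<v\>^\gamma\|wg\|_\infty\|wh\|_\infty,\label{C0}\\
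w|Q^+(g,h)|&\le C\|wg\|_4\|wh\|_4,\label{C1}\\
w|Q^+(g,g)|&\le C\<v\>^\gamma\|wg\|_\infty\|\<\cdot\>^\gamma wg\|_1.\label{C2}
\end{align}
\end{lemma}

\begin{proof}
Conservation of energy gives $w(v)=w(v')w(v_*')e^{-a|v_*|^2}$, and \eqref{C0} follows. Writing $u=s\omega+y$ with $y\in\omega^\perp$, we get
\begin{equation}\label{Carleman}
Q^+(g,h)(v)=\int_{S^2}\int_\R\int_{\omega^\perp}B\,g(v+s\omega)\,h(v+y)\,\d y\,\d s\,\d\omega,
\end{equation}
where $B\le C|s||u|^{\gamma-1}$. Put $z=s\omega$, $G=w|g|$ and $H=w|h|$. Then
$$w|Q^+(g,h)|\le C\int|y+z|^{\gamma-1}e^{-a|v+y+z|^2}G(v+z)H(v+y)\,m(\d y,\d z).$$
Here $m=\delta(y\cdot z)\,\d y\,\d z$ is symmetric in $(y,z)$; for fixed $z$, it is $|z|^{-1}$ times the area measure of $z^\perp$.

If $g=h$, we may restrict to $|y|\le|z|$. Integrating in $y$ gives the bound $C\|G\|_\infty\int|z|^\gamma G(v+z)\,\d z$, hence \eqref{C2}.

In general, since $|y+z|^{\gamma-1}\le|y|^{\gamma-1}$ and $\gamma-1\in[-1,0]$,
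$$\frac1{|z|}\int_{z^\perp}|y+z|^{\gamma-1}e^{-a|v+y+z|^2}\d y\le C\,\ell(z),\qquad \ell(z):=\frac{e^{-a(|z|+v\cdot z/|z|)^2}}{|z|}.$$
In polar coordinates one sees that $\|\ell\|_2\le C$, uniformly in $v$. By the Cauchy--Schwarz inequality,
$$w|Q^+(g,h)|\le C\Big(\int\ell\,G(v+\cdot)^2\Big)^{1/2}\Big(\int\ell\,H(v+\cdot)^2\Big)^{1/2}\le C\|G\|_4\|H\|_4.\qedhere$$
\end{proof}

Given continuous functions $\lambda\ge0$ and $S$, the linear equation obtained from \eqref{SBE} by replacing $Q(f,f)$ with $S-\lambda f$ is solved by
\begin{equation}\label{FK}
f_0(Y_{0,t},v)\,e^{-\int_0^t\lambda(r,Y_{r,t},v)\d r}+\int_0^tS(s,Y_{s,t},v)\,e^{-\int_s^t\lambda(r,Y_{r,t},v)\d r}\,\d s,
\end{equation}
where $Y_{s,t}=Y_{s,t}(x,v)$. For deterministic $\lambda$ and $S$, the expectation of \eqref{FK} solves the corresponding linear version of \eqref{DBE}, by the Feynman--Kac formula.

For $\alpha,T>0$ we use the weights
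\begin{equation}\label{weight}
w_t(v)=\exp\big(\alpha(2-t/T)|v|^2\big),\quad 0\le t\le T.
\end{equation}
They satisfy $\<v\>^\gamma w_t/w_s\le C(t-s)^{-1/2}$ for $s<t$.

\begin{lemma}\label{lem-local}
Let $f_0\in\G$ with $f_0\le Ce^{-3\alpha|v|^2}$. For each of the equations \eqref{SBE} and \eqref{DBE}, there are $T_w\in(0,T]$ and a solution on $[0,T_w)$ such that $\|\<v\>w_tf(t)\|_\infty$ is locally bounded. If $\|w_tf(t)\|_\infty$ is bounded on $[0,T_w)$, then $T_w=T$ and the solution extends to $[0,T]$. Two solutions with the same datum coincide on their common interval.
\end{lemma}

\begin{proof}
Put $f^{(0)}=0$, and define $f^{(n+1)}\ge0$ by \eqref{FK}, or by its expectation, with $\lambda=\nu(f^{(n)})$ and $S=Q^+(f^{(n)},f^{(n)})$. The difference $f^{(n+1)}-f^{(n)}$ solves a linear equation with the same $\lambda$, and with source
$$Q^+(f^{(n)},f^{(n)})-Q^+(f^{(n-1)},f^{(n-1)})-f^{(n)}\nu(f^{(n)}-f^{(n-1)}).$$
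By \eqref{C0} and the integrability of $(t-s)^{-1/2}$, the iteration is bounded and contracting in the norm $\sup_t\|w_tf(t)\|_\infty$ on a short interval. The length of this interval depends only on $\alpha$, $T$ and the weighted norm at its left end. Restarting gives $T_w$ and the continuation property.

Using \eqref{C0} once more, on compact subintervals of $[0,T_w)$ we have
$$w_tf\le w_0f_0+C\int_0^t\<v\>^\gamma e^{-\alpha(t-s)|v|^2/T}\d s\le C\<v\>^{-1}.$$
Any two solutions have finite weighted norm when $\alpha$ is small, so the same difference estimate gives uniqueness.
\end{proof}

For \eqref{SBE} the iterates are adapted, so $f$ is adapted and $T_w$ is a stopping time. The life span $T_N$ is the supremum of $T_w$ over the admissible rational $\alpha$ and $T$.

The continuation criterion needs the map $v\mapsto Y_{s,t}(x,v)$ to be nondegenerate. This cannot be expected for all $v$ at once, but it holds on an exponentially large ball.

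\begin{lemma}\label{lem-flow}
Fix $N,\kappa,T$. There are $c>0$ and an a.s.\ finite random integer $j_0\ge1$ such that
$$|\partial_vY_{s,t}(x,v)+(t-s)I|\le(t-s)/2$$
whenever $j\ge j_0$, $0\le s<t\le T$, $t-s\le c/j$, $x\in\R^3$ and $|v|\le2^j$.
\end{lemma}

\begin{proof}
Let $J_{s,r}(y,v)=D\varphi^v_{s,r}(y)$. By variation of constants,
$$\partial_vY_{s,t}=-\int_s^tJ_{s,r}(Y_{s,t},v)^{-1}\d r.$$
Hence it suffices to show $|J_{s,r}(y,v)-I|\le1/3$ for all $y$, all $r-s\le c/j$ and all $|v|\le2^j$.

For fixed $(s,y,v)$, the matrix $J$ solves a linear It\^o equation with coefficients bounded independently of $(s,y,v)$. Stopping when $|J-I|=1/4$ and using the exponential martingale inequality, we get
\begin{equation}\label{exp-mart}
\P\Big(\sup_{s\le r\le s+\theta}|J_{s,r}(y,v)-I|\ge1/4\Big)\le Ce^{-c_1/\theta}.
\end{equation}

On the set $\{0\le s\le r\le T,\ y\in[0,1]^3,\ |v|\le2^j\}$, the usual moment estimates for flows \cite[Section 4.5]{Kun} bound the $L^q(\Omega)$ norm of an increment of $J$ by $C_q2^j$ times the square root of the distance, for distances at most $1$. Here $2^j$ is the size of the drift. By Kolmogorov's criterion and the Borel--Cantelli lemma, the $\frac14$-H\"older constant of $J$ on this set is at most $2^{C_1j}$ for all large $j$. So it is enough to have $|J-I|<1/4$ on a grid of at most $2^{C_2j}$ points $(s,y,v)$, for $r-s\le2c/j$. By \eqref{exp-mart}, this fails with probability at most $C2^{C_2j}e^{-c_1j/(2c)}$, which is summable if $c$ is small.
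\end{proof}

\begin{proposition}\label{prop-cont}
In the setting of Lemma \ref{lem-local} for \eqref{SBE}, let $n(t,x)=\|w_tf(t,x,\cdot)\|_4$. Almost surely on the event $\{\int_0^{T_w}\|n(t)\|_{16}^{16}\,\d t<\infty\}$, the solution exists on $[0,T]$.
\end{proposition}

\begin{proof}
We argue pathwise on this event, and constants may be random. Let $L(t)=\sup_xn(t,x)$, which is locally bounded on $[0,T_w)$ by Lemma \ref{lem-local}. Dropping the loss term and using \eqref{C1}, we obtain
\begin{equation}\label{n-ineq}
\begin{aligned}
\|w_tf(t)\|_\infty&\le C+C\int_0^tL(s)^2\d s,\\
n(t,x)&\le C+C\int_0^t\Big(\int e^{-4\alpha\tau|v|^2/T}n(s,Y_{s,t}(x,v))^8\,\d v\Big)^{1/4}\d s,
\end{aligned}
\end{equation}
where $\tau=t-s$. So we only have to bound $L$.

Suppose $\tau\le c/j_0$, and let $j=\lfloor c/\tau\rfloor$. By Lemma \ref{lem-flow}, the map $v\mapsto Y_{s,t}(x,v)$ is injective on $\{|v|\le2^j\}$, with Lipschitz constant at most $3\tau/2$ and Jacobian at least $(\tau/2)^3$. The integral of $n(s,Y_{s,t})^{16}$ over the intersection of this ball with a unit cube is therefore at most $C\tau^{-3}\|n(s)\|_{16}^{16}$. Summing over cubes with the Gaussian weight gives $C\tau^{-9/2}\|n(s)\|^{16}_{16}$. By the Cauchy--Schwarz inequality, the ball contributes at most
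$$C\big(\tau^{-3/4}\tau^{-9/4}\|n(s)\|_{16}^8\big)^{1/4}=C\tau^{-3/4}\|n(s)\|^2_{16}$$
to the time integrand in \eqref{n-ineq}. Its integral is bounded uniformly in $t$, by H\"older's inequality, because $\frac34\cdot\frac87<1$.

The set $\{|v|>2^j\}$ contributes at most
$$C\tau^{-3/8}e^{-\alpha\tau4^j/(2T)}L(s)^2\le C\,k(\tau)L(s)^2,\qquad k(\tau):=\exp(-e^{c/\tau}).$$
For $\tau>c/j_0$ the whole integrand is bounded by $Ck(\tau)L(s)^2$. Hence
$$L(t)\le U(t):=C+C\int_0^tk(t-s)L(s)^2\,\d s.$$
Since $k$ is increasing, $U$ is continuous and nondecreasing.

Assume that $U$ is unbounded on $[0,T_w)$. For large $i$, choose $t_i$ with $U(t_i)=\lambda_i:=\exp(3^i)$. Let $\theta_i=c/\log(2\cdot3^i)$, so that $k(\theta_i)=\lambda_i^{-2}$. Splitting the integral at $t_i-\theta_i$ gives
$$\lambda_i\le C+CT+CT\,U\big((t_i-\theta_i)_+\big)^2.$$
As $\lambda_{i-1}=\lambda_i^{1/3}$, this forces $t_i-\theta_i>t_{i-1}$ for all large $i$. But $\sum_i\theta_i=\infty$, a contradiction.
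\end{proof}

\section{Global solutions to the limit equation}\label{sec4}

Here we prove Theorem \ref{thm-limit}. We fix $T>0$ and $f_0\in\G$, $f_0\not\equiv0$. By Lemma \ref{lem-local}, there is $t_0\in(0,T)$ such that the solution of \eqref{DBE}, denoted in this section by $f$, exists on $[0,t_0]$. Suppose it exists on $[0,T']$, with $t_0\le T'\le T$. The constants below may depend on $f_0,\kappa,T,t_0$, but not on $T'$. We write $F(t,v)=\sup_xf(t,x,v)$.

For each $v$, the operator $P_\tau$ is the heat semigroup followed by a translation. Thus
\begin{equation}\label{heat}
|P_\tau g|_{k,p}\le C\big(1+(\kappa\tau)^{-\frac32(\frac1q-\frac1p)}\big)|g|_{k,q},\quad q\le p,
\end{equation}
with constant $1$ when $p=q$. Dropping the loss term, we have
\begin{equation}\label{Duh}
f(t)\le P_{t-s}f(s)+\int_s^tP_{t-r}Q^+(f,f)(r)\,\d r.
\end{equation}
Minkowski's inequality and the change of variables $(v,v_*)\mapsto(v',v_*')$ give
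\begin{equation}\label{bil}
|Q^+(f,f)|_{k,q}\le C|f|_{0,\infty}|f|_{k+\gamma,q},\quad0\le k\le1.
\end{equation}
Finally, $|f|_{2,1}$ is conserved, so by H\"older's inequality
\begin{equation}\label{interp}
|f|_{2\theta,q}\le|f|_{0,p}^{1-\theta}|f_0|_{2,1}^\theta,\qquad\frac1q=\frac{1-\theta}p+\theta,\quad 0\le\theta\le1.
\end{equation}

\begin{lemma}\label{lem-density}
Under \eqref{H}, we have $|f(t)|_{1/4,\infty}+|f(t)|_{5/4,8/5}\le C$ on $[0,T']$.
\end{lemma}

\begin{proof}
We first bound $|f|_{0,\infty}$.

Let $\gamma<1$, and set $(\rho,j,e)=\int(1,v,\<v\>^2)f\,\d v$. Then
$$\partial_t\rho-\kappa\Delta\rho=-\div j,\qquad|j|\le(\rho e)^{1/2},$$
and $\|e\|_1$ is constant. For $1\le p<3$ and $\frac1q=\frac12+\frac1{2p}$, we have $\|j\|_q\le C\|\rho\|_p^{1/2}$. The operator $\nabla e^{\kappa\tau\Delta}$ maps $L^q$ to $L^p$ with norm at most $C\tau^{-\frac54+\frac3{4p}}$, which is integrable since $p<3$. Thus $\sup_t\|\rho\|_p\le C+C\sup_t\|\rho\|_p^{1/2}$, and $\|\rho\|_p\le C$ for every $p<3$.

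Next,
$$|Q^+(f,f)|_{0,1}\le C\int_{\T^3}\rho^{2-\gamma/2}e^{\gamma/2}\,\d x\le C\|\rho\|_{(4-\gamma)/(2-\gamma)}^{2-\gamma/2}\le C,$$
because $(4-\gamma)/(2-\gamma)<3$. By \eqref{heat} and \eqref{Duh}, $|f|_{0,p}\le C$ for every $p<3$. Apply \eqref{interp} with $\theta=\gamma/2$. As $p\uparrow3$, the exponent $1/q$ tends to $(1+\gamma)/3<2/3$. Hence $|f|_{\gamma,q}\le C$ for some $q>3/2$. Now \eqref{heat}--\eqref{bil} yield
$$|f(t)|_{0,\infty}\le|f_0|_{0,\infty}+C\int_0^t(t-s)^{-3/(2q)}|f(s)|_{0,\infty}\,\d s,$$
and the singular Gronwall lemma bounds $|f|_{0,\infty}$.

Let now $\gamma=1$, and put $m(t)=\sup_{s\le t}|f(s)|_{0,\infty}$. We use \eqref{Duh} with $s=(t-1/\kappa)_+$. If $s>0$, the first term is controlled by the mass, which is at most $m(0)$. For the integral we use \eqref{heat} and \eqref{bil} with $q=2$, and \eqref{interp} with $\theta=1/2$, $p=\infty$. This gives
$$m(t)\le C_0m(0)+C_0\kappa^{-1}|f_0|_{2,1}^{1/2}m(t)^{3/2},$$
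with $C_0\ge1$ depending only on $b$. If $K=(2C_0)^{3/2}$, then by \eqref{H} the continuous function $m$ cannot reach the value $2C_0m(0)$.

In both cases, \eqref{interp} with $\theta=5/8$ and $p=\infty$ bounds $|f|_{5/4,8/5}$. By \eqref{bil}, $|Q^+(f,f)|_{1/4,8/5}\le C$. Since $\frac32\cdot\frac58<1$, \eqref{heat} and \eqref{Duh} bound $|f|_{1/4,\infty}$.
\end{proof}

\begin{lemma}\label{lem-lower}
There are $c_1,C_1>0$ such that $\nu(f)(t,x,v)\ge c_1\<v\>^\gamma-C_1$ for all $t\in[t_0,T']$, $x$ and $v$.
\end{lemma}

\begin{proof}
Let $M$ be the mass. By conservation of energy, there is $R$ such that the velocities $|v|\le R$ carry at least $M/2$ at all times. For $|v|\le R$ and $t\ge t_0$, the Feynman--Kac formula gives
$$f(t,x,v)\ge\E\big[f(t-t_0,Y_{t-t_0,t},v)e^{-V}\big],\qquad V=\int_{t-t_0}^t\nu(f)(r,Y_{r,t},v)\,\d r.$$
By Lemma \ref{lem-density}, $\nu(f)(r,\cdot,v)$ is bounded in $L^{8/5}(\T^3)$, so $\E V\le C$ by the heat kernel estimate. The heat kernel of $\T^3$ at time $\kappa t_0$ is bounded below by some $c>0$. Also $e^{-V}\ge e^{-\Lambda}(1-V/\Lambda)$ for every $\Lambda>0$. Therefore
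$$\int_{|v|\le R}f(t,x,v)\,\d v\ge e^{-\Lambda}\Big(\frac{cM}2-\frac C\Lambda|f(t-t_0)|_{0,\infty}\Big),$$
which is bounded below by a positive constant if $\Lambda$ is large. Hence $\nu(f)\ge c'(|v|-R)^\gamma$ for $|v|>R$.
\end{proof}

\begin{lemma}\label{lem-moment}
There is $a>0$, independent of $T'$, such that $\int F(t,v)e^{a|v|^2}\d v\le C$ on $[0,T']$.
\end{lemma}

\begin{proof}
On $[0,t_0]$ this holds for all small $a$. For integers $L\ge n\ge1$, let
$$\phi(X)=\sum_{l=n}^L\frac{X^l}{l!},\qquad\Phi(t)=\int F(t,v)\phi(a|v|^2)\,\d v.$$
The function $\Phi$ is finite and continuous. We apply the Feynman--Kac formula between two close times and use Lemma \ref{lem-lower}. For $t\ge t_0$, the upper right derivative then satisfies
\begin{equation}\label{Dini}
D^+\Phi\le\int\big(Q^+(F,F)-(c_1\<v\>^\gamma-C_1)F\big)\phi(a|v|^2)\,\d v.
\end{equation}

The measure $|u\cdot\omega|\,\d\omega/|u|$ is mapped by $\omega\mapsto v'$ to a uniform measure on the sphere with diameter $[v,v_*]$. On this sphere $|v'|^2=E/2+A\mu$, where $E=|v|^2+|v_*|^2$, $0\le A\le E/2$, and $\mu$ is uniform on $[-1,1]$. By convexity, the mean of $|v'|^{2l}$ is at most $E^l/(l+1)$. Put $X=a|v|^2$ and $X_*=a|v_*|^2$. By \eqref{kernel} and symmetry,
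$$\int Q^+(F,F)\phi(a|v|^2)\,\d v\le\frac Cn\iint_{|v_*|\le|v|}F(v)F(v_*)\<v\>^\gamma\phi(X+X_*)\,\d v_*\d v.$$

Expand $\phi(X+X_*)$ in monomials $X^iX_*^l$, and separate those with $i\ge n$ from the others. For $i<n$ and $X_*\le X$ we have $X^iX_*^{n-i}\le(X_*/X)X^n$. It follows that
$$\phi(X+X_*)\le\Big(1+C_n\frac{X_*}X\Big)\phi(X)\sum_{l\le L}\frac{X_*^l}{l!}.$$
The last sum is at most $3+C_n\phi(X_*)$, and $X_*/X\le(\<v_*\>/\<v\>)^{1/4}\le1$. Lemma \ref{lem-density} now gives
$$\int Q^+(F,F)\phi(a|v|^2)\,\d v\le\int F\phi(a|v|^2)\<v\>^\gamma\Big(\frac Cn+C_n\Phi+C_n\<v\>^{-1/4}\Big)\d v,$$
with constants independent of $a$ and $L$.

Fix $n$ so that $C/n\le c_1/3$. We have $C_n\<v\>^{\gamma-1/4}\le\frac{c_1}3\<v\>^\gamma+C$. So, as long as $C_n\Phi\le c_1/3$, \eqref{Dini} gives $D^+\Phi\le C\Phi$. Moreover
$$\Phi(t_0)\le\int F(t_0,v)(e^{a|v|^2}-1)\,\d v\to0\quad\text{as }a\to0.$$
For a small $a$, independent of $L$ and $T'$, the bound $C_n\Phi\le c_1/3$ therefore holds on $[t_0,T']$. We let $L\to\infty$ and use $e^X\le3+C_n\sum_{l\ge n}X^l/l!$.
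\end{proof}

We can now complete the argument.

\begin{proof}[Proof of Theorem \ref{thm-limit}]
Take $\alpha\le a/4$ so small that Lemma \ref{lem-local} applies. By \eqref{Duh}, \eqref{C2} and Lemma \ref{lem-moment}, for $t<T_w$,
$$\|w_tF(t)\|_\infty\le C+C\int_0^t(t-s)^{-1/2}\|w_sF(s)\|_\infty\,\d s.$$
So this norm is bounded, and the solution exists on $[0,T]$. Since $T$ is arbitrary, the theorem follows.
\end{proof}

\section{The two-point motion}\label{sec5}

The constants in this section do not depend on $N$. Let $|z|$ be the distance from $z\in\T^3$ to the origin, and put $A_N(z)=C_N(0)-C_N(z)$.

\begin{lemma}\label{lem-ell}
There are $c,C>0$ and $N_0$ such that, for all $N\ge N_0$ and $z\in\T^3$,
$$c\kappa\min(N^2|z|^2,1)\,I\le A_N(z)\le C\kappa\min(N^2|z|^2,1)\,I.$$
\end{lemma}

\begin{proof}
Write $\hat k=k/|k|$. For a unit vector $\xi$, the quantity $\xi\cdot A_N(z)\xi/(3\kappa)$ is the mean over $\Lambda_N$ of $|\hat k\times\xi|^2(1-\cos2\pi k\cdot z)$. This gives the upper bound.

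If the lower bound fails, it fails along a sequence $N\to\infty$, $z_N\in[-\frac12,\frac12]^3\setminus\{0\}$, $\xi_N\to\xi$, with the ratio of the two sides tending to zero. We may assume that one of three cases occurs.

If $Nz_N\to0$ and $z_N/|z_N|\to\zeta$, the mean divided by $N^2|z_N|^2$ tends to a positive multiple of $\int_{|k|\le1}|\hat k\times\xi|^2(k\cdot\zeta)^2\d k$. If $Nz_N\to\zeta\ne0$, the mean tends to a positive multiple of $\int_{|k|\le1}|\hat k\times\xi|^2(1-\cos2\pi k\cdot\zeta)\,\d k$. If $N|z_N|\to\infty$, we sum by parts in the direction of the largest coordinate of $z_N$. The cosine terms then contribute $O((N|z_N|)^{-1})$, and the mean tends to $2/3$. All three limits are positive, a contradiction.
\end{proof}

Fix $t$, $x$ and $v_1\ne v_2$, and let $u=v_1-v_2$. The difference
$$Z_\tau=Y_{t-\tau,t}(x,v_1)-Y_{t-\tau,t}(x,v_2),$$
viewed on $\T^3$, is a diffusion starting from $0$. Since $\div A_N=0$, its generator is
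$$\mathcal L=\div(A_N\nabla)-u\cdot\nabla.$$
The diffusion degenerates at the starting point, and only the drift can make the process leave it.

\begin{proposition}\label{prop-kernel}
For $N\ge N_0$ and $0<\tau\le t\le T$, the law of $Z_\tau$ has a density bounded by $C\tau^{-9/2}u_*^{-3}$, where $u_*=\min(|u|,1)$ and $C=C(\kappa,T)$.
\end{proposition}

\begin{proof}
The operator $\mathcal L$ generates the SDE with smooth diffusion fields $\eps_N(\sigma_{k,i}(z)-\sigma_{k,i}(0))$. Its semigroup preserves smoothness and contracts every $L^p(\T^3)$. The adjoint semigroup is obtained by changing $u$ into $-u$. It is therefore enough to prove that, for smooth $\phi_0$, the function $\phi(\tau)=e^{\tau\mathcal L}\phi_0$ satisfies
\begin{equation}\label{Nash-goal}
\|\phi(\theta)\|_2^2\le C\theta^{-9/2}u_*^{-3}\|\phi_0\|_1^2,\quad0<\theta\le1.
\end{equation}

Let $D=\int A_N\nabla\phi\cdot\nabla\phi$, so that $\frac{\d}{\d\tau}\|\phi\|_2^2=-2D$. For $0<r\le1/8$, put
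$$I_r=\int_{|z|<r}\phi^2,\qquad O_r=\int_{|z|\ge r}\phi^2.$$
We need three inequalities.

First, Nash's inequality on $\T^3$ reads $\|\psi\|_2^2\le C\eta^2\|\nabla\psi\|_2^2+C\eta^{-3}\|\psi\|_1^2$ for $0<\eta\le1$. Apply it to $\phi$ times a cutoff which vanishes for $|z|\le r/2$ and equals $1$ for $|z|\ge r$. As $A_N\ge cr^2I$ for $|z|\ge r/2$, we get
\begin{equation}\label{out}
O_r\le C\eta^2r^{-2}(D+\|\phi\|_2^2)+C\eta^{-3}\|\phi_0\|_1^2.
\end{equation}

Second, apply Hardy's inequality $\int_{\R^3}\psi^2\le\frac49\int_{\R^3}|z|^2|\nabla\psi|^2$ to $\phi$ times a cutoff which equals $1$ for $|z|\le r$ and vanishes for $|z|\ge2r$. On that ball $|z|^2I\le C(r^2+N^{-2})A_N$, so
\begin{equation}\label{in1}
I_r\le C(r^2+N^{-2})D+CO_r.
\end{equation}

Third, let $\chi(z)=\chi_0(z/r)$, where $\chi_0$ is smooth, supported in $\{|z|<2\}$, and equal to $u\cdot z/|u|$ for $|z|\le1$. We have
$$\frac{\d}{\d\tau}\int\chi\phi^2=\int(u\cdot\nabla\chi)\phi^2-2\int\chi A_N\nabla\phi\cdot\nabla\phi-2\int\phi A_N\nabla\phi\cdot\nabla\chi.$$
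Since $A_N\nabla\chi\cdot\nabla\chi\le CN^2$, this gives
\begin{equation}\label{in2}
I_r\le\frac r{|u|}\Big(\frac{\d}{\d\tau}\int\chi\phi^2+CD+CN^2\|\phi\|_2^2\Big)+CO_r.
\end{equation}

Now fix $\theta\le1$ and a small $\delta>0$, and choose
$$r=\delta^2\theta u_*,\qquad\eta=r(\delta\theta)^{1/2}.$$
Let $y=\|\phi(\theta)\|_2^2$. On $[\theta,2\theta]$ we have $\|\phi\|_2^2\le y$ and $\int D\,\d\tau\le y/2$. We integrate \eqref{in1} if $N^{-2}\le\delta\theta$, and \eqref{in2} if $N^2<1/(\delta\theta)$. In either case
$$\int_\theta^{2\theta}I_r\,\d\tau\le C\delta\theta y+C\int_\theta^{2\theta}O_r\,\d\tau.$$
Together with \eqref{out} and the monotonicity of $\|\phi\|_2$, this yields
$$\|\phi(2\theta)\|_2^2\le C\delta\|\phi(\theta)\|_2^2+C_\delta\theta^{-9/2}u_*^{-3}\|\phi_0\|_1^2.$$
Choose $\delta$ with $2^{9/2}C\delta\le1/2$. Multiplying by $(2\theta)^{9/2}$ and taking the supremum over $\theta\le1/2$ proves \eqref{Nash-goal}.
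\end{proof}

We draw two consequences. The first is an averaging estimate which doubles the exponent of integrability.

\begin{corollary}\label{cor-avg}
Let $\psi$ be a probability density on $\R^3$, let $0\le s<t\le T$, and define
$$\A G(x)=\int\psi(v)\,G(Y_{s,t}(x,v))\,\d v.$$
For $N\ge N_0$ and deterministic $G\in L^2(\T^3)$,
$$\|\A G\|_{L^4(\Omega\times\T^3)}\le C(t-s)^{-9/8}\|G\|_2,$$
where $C$ depends only on $\kappa$, $T$ and an upper bound for $\psi$.
\end{corollary}

\begin{proof}
Let $\tau=t-s$, and let $E\subset\T^3$ be a Borel set. The law of $(Y_{s,t}(x,v_i)-x)_{i=1,2}$ does not depend on $x$, because the noise is homogeneous. By Proposition \ref{prop-kernel},
$$\E\int_{\T^3}{\bf1}_E(Y_{s,t}(x,v_1)){\bf1}_E(Y_{s,t}(x,v_2))\,\d x=\E\big[({\bf1}_E*{\bf1}_{-E})(Z_\tau)\big]\le C\tau^{-9/2}u_*^{-3}|E|^2.$$

Put $V=\A{\bf1}_E\in[0,1]$, and write $V^2$ as an integral over $(v_1,v_2)$. The region $|v_1-v_2|\le\varrho$ contributes at most $C\varrho^3V$. Given $0<\lambda<1$, take $\varrho^3=c\lambda$ with $c$ small. On $\{V>\lambda\}$ this contribution is at most $V^2/2$, so the remaining region contributes at least $\lambda^2/2$. By Markov's inequality,
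$$(\P\otimes\d x)(V>\lambda)\le C\lambda^{-3}\tau^{-9/2}|E|^2.$$
Thus $\A$ is of restricted weak type $(3/2,3)$ with constant $C\tau^{-3/2}$. It is also a contraction on $L^\infty$. The Marcinkiewicz theorem for restricted weak type operators \cite[Theorem 1.4.19]{Gra}, with parameter $3/4$ on the first pair, shows that $\A$ maps $L^2$ to $L^{4,2}\subset L^4$ with norm $C\tau^{-9/8}$.
\end{proof}

The second consequence is the form that the mechanism of \cite{Gal,FGL} takes here: the covariation vanishes while the corrector stays fixed.

\begin{corollary}\label{cor-indep}
Fix $t$, $x$ and $v_1\ne v_2$. As $N\to\infty$, the pair of paths $\tau\mapsto Y_{t-\tau,t}(x,v_i)$, $i=1,2$, converges in law to a pair of independent paths with the same marginal laws.
\end{corollary}

\begin{proof}
Each $M^i_\tau=Y_{t-\tau,t}(x,v_i)-x+\tau v_i$ is a Brownian motion with covariance $2\kappa I$, so the pairs are tight. Their joint variation is $\int_0^\cdot C_N(Z_\tau)\,\d\tau$. For $\delta>0$, Proposition \ref{prop-kernel} gives
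$$\E\int_0^t|C_N(Z_\tau)|\,\d\tau\le C\delta+C\delta^{-9/2}u_*^{-3}\|C_N\|_1.$$
By \eqref{cov}, the left side tends to $0$. Every limit point is therefore a continuous martingale with quadratic variation $2\kappa\tau I_6$, and we conclude by L\'evy's theorem.
\end{proof}

\section{Convergence to the diffusive Boltzmann equation}\label{sec6}

We work under the assumptions of Theorem \ref{thm-main}, with $T$ fixed and $N\ge N_0$. By Theorem \ref{thm-limit}, there is $\alpha>0$ such that $\bar f$ on $[0,T]$ and all the $f_0^N$ are bounded by $Ce^{-4\alpha|v|^2}$. Let $w_t$ be the weight \eqref{weight}. Constants do not depend on $N$.

The solution $f^N$ keeps oscillating in $x$, so we do not compare it with $\bar f$ directly. Let $g=g^N$ be the random function \eqref{FK} with datum $f_0$ and with
$$\lambda=\nu(\bar f),\qquad S=Q^+(\bar f,\bar f).$$
Then $\E g=\bar f$, and $0\le g\le Ce^{-3\alpha|v|^2}$ by \eqref{C0}. Setting $\xi=g-\bar f$, the defect of $g$ as a solution of \eqref{SBE} is
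$$R=Q^+(g,g)-Q^+(\bar f,\bar f)-g\,\nu(\xi)=Q^+(\xi,g)+Q^+(\bar f,\xi)-g\,\nu(\xi).$$
With $h_0=f_0^N-f_0$, define
$$r(t,x)=\big\|w_0\sup_y|h_0(y,\cdot)|\big\|_4+\int_0^t\big\|w_t(v)R(s,Y_{s,t}(x,v),v)\big\|_{L^4_v}\,\d s.$$

\begin{lemma}\label{lem-res}
For all $(t,x)$ and $v_1\ne v_2$, we have
\begin{equation}\label{decor}
\E[\xi(t,x,v_1)\xi(t,x,v_2)]\to0 .
\end{equation}
Moreover, $\varrho_N:=\|r\|_{L^{16}(\Omega\times(0,T)\times\T^3)}\to0$.
\end{lemma}

\begin{proof}
By \eqref{FK}, $\xi(t,x,v)$ is a bounded continuous functional of the path $Y_{\cdot,t}(x,v)$. This functional does not depend on $N$, and it has mean zero. So \eqref{decor} follows from Corollary \ref{cor-indep}.

We have $|\xi|\le Ce^{-3\alpha|v|^2}$. Consider the integral of $\xi(t,x,\cdot)$, against a fixed function of polynomial growth, over $\R^3$, over a plane or over a line. In each case the diagonal $v_1=v_2$ is negligible. By \eqref{decor} and dominated convergence, such an integral tends to $0$ in $L^2(\Omega)$.

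This applies directly to $\nu(\xi)$. In the representation \eqref{Carleman}, it applies to the integral in $s$ for $Q^+(\xi,g)$, and to the integral in $y$ for $Q^+(\bar f,\xi)$. In both terms the other factor has a deterministic Gaussian bound. Hence $\E|R(t,x,v)|\to0$ at every point.

By \eqref{C0}, $w_0|R|\le C\<v\>e^{-\alpha|v|^2}$, so $r$ is uniformly bounded. Since $Y_{s,t}(\cdot,v)$ preserves the measure,
$$\varrho_N^{16}\le C\,\E\int_0^T\!\!\int_{\T^3}r^4\le C\big\|w_0\sup_y|h_0(y,\cdot)|\big\|_4^4+C\,\E\int_0^T\!\!\iint(w_0|R|)^4\,\d x\,\d v\,\d s.$$
Both terms tend to $0$ by dominated convergence.
\end{proof}

We are ready for the proof of the main result.

\begin{proof}[Proof of Theorem \ref{thm-main}]
Write $f=f^N$. For $t<T_w$, let
$$h=f-g,\qquad\eta(t,x)=\|w_th(t,x,\cdot)\|_4.$$
The function $h$ solves the linear equation with datum $h_0$, damping $\nu(f)\ge0$ and source $S+R$, where now
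$$S=Q^+(h,h)+Q^+(g,h)+Q^+(h,g)-g\,\nu(h).$$
By \eqref{C1}, the bound on $g$, and $|\nu(h)|\le C\<v\>^\gamma\eta$, we have $w_s|S|\le C(\eta+\eta^2)$ uniformly in $v$.

Let $\A_{s,t}$ be the operator of Corollary \ref{cor-avg}, with $\psi$ the probability density proportional to $(w_t/w_s)^4=e^{-4\alpha(t-s)|v|^2/T}$. These densities are uniformly bounded. We use \eqref{FK}, discard the damping, multiply by $w_t$ and take the norm in $L^4_v$. This gives
\begin{equation}\label{eta}
\eta(t)\le r(t)+C\int_0^t(t-s)^{-3/8}\Big[\big(\A_{s,t}\eta(s)^4\big)^{1/4}+\big(\A_{s,t}\eta(s)^8\big)^{1/4}\Big]\d s.
\end{equation}

For $\delta>0$, define the stopping time
$$T_\delta=T_w\wedge\inf\Big\{t<T_w:\int_0^t\|\eta(s)\|_{16}^{16}\,\d s\ge\delta^{16}\Big\},$$
and let $y(t)=\|\eta(t)\|_{16}{\bf1}_{\{t<T_\delta\}}$. Thus $\|y\|_{L^{16}(0,T)}\le\delta$. Put $\hat\eta(s)=\eta(s)/y(s)$ if $y(s)>0$, and $\hat\eta(s)=0$ otherwise, and set
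$$\Gamma(t,s)=(t-s)^{-3/8}\big\|\big(\A_{s,t}\hat\eta(s)^8\big)^{1/4}\big\|_{16}.$$
The function $\hat\eta(s)^8$ has $L^2$ norm at most $1$. It is determined by the noise up to time $s$, and so it is independent of $Y_{s,t}$. Applying Corollary \ref{cor-avg} conditionally, we find
\begin{equation}\label{Gamma}
\|\Gamma(t,s)\|_{L^{16}(\Omega)}\le C(t-s)^{-\frac38-\frac9{32}}=C(t-s)^{-21/32}.
\end{equation}

By Jensen's inequality and preservation of the measure, $\|(\A_{s,t}\eta^4)^{1/4}\|_{16}\le\|\eta\|_{16}$. Taking the $L^{16}_x$ norm in \eqref{eta}, we obtain for all $t\le T$
\begin{equation}\label{Volterra}
y(t)\le\|r(t)\|_{16}+C\int_0^t(t-s)^{-3/8}y(s)\,\d s+C\int_0^t\Gamma(t,s)y(s)^2\,\d s.
\end{equation}
By H\"older's inequality, the last integral is at most $\delta^2H(t)$, where
$$H(t)=\Big(\int_0^t\Gamma(t,s)^{8/7}\d s\Big)^{7/8}.$$
Since $\frac{21}{32}\cdot\frac87=\frac34$, Minkowski's inequality and \eqref{Gamma} give $\|H(t)\|_{L^{16}(\Omega)}\le C$.

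The linear term in \eqref{Volterra} is absorbed pathwise: multiply by $e^{-\Lambda t}$, with $\Lambda$ large, and use Young's inequality in $L^{16}(0,T)$. Taking expectations afterwards, we get
$$\E\|y\|^{16}_{L^{16}(0,T)}\le C(\varrho_N+\delta^2)^{16}.$$
Choose $\delta=\delta_N=\varrho_N^{1/2}+1/N$, which tends to $0$ by Lemma \ref{lem-res}. Then
$$\P\big(\|y\|_{L^{16}(0,T)}=\delta_N\big)\le C(\varrho_N/\delta_N+\delta_N)^{16}\to0.$$

Outside this event we have $T_{\delta_N}=T_w$ and $\int_0^{T_w}\|\eta\|_{16}^{16}\,\d t<\delta_N^{16}$. As $\|w_tf(t,x,\cdot)\|_4\le\eta(t,x)+C$, Proposition \ref{prop-cont} shows that the solution exists on $[0,T]$. By Lemma \ref{lem-local} it extends beyond $T$. Hence $\P(T_N>T)\to1$.

Finally, let $\phi$ have polynomial growth. Then $|\int\phi h\,\d v|\le C\eta$, whose norm in $L^2((0,T)\times\T^3)$ is at most $C\delta_N$ outside the same event. By \eqref{decor}, $\int\phi\xi\,\d v\to0$ in $L^2(\Omega\times(0,T)\times\T^3)$. Since $f^N-\bar f=h+\xi$, the proof is complete.
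\end{proof}

\section{Consequences of the scaling limit}\label{sec7}

\subsection{Global solutions with an arbitrarily small noise}

Theorem \ref{thm-main} holds for every datum in $\G$, and this class is preserved by the dynamics. We can therefore iterate it.

\begin{proof}[Proof of Theorem \ref{thm-global}]
Let $\gamma<1$, and suppose that $N_0,\dots,N_{n-1}$ have been chosen; here $N_0$ denotes the first term of the sequence in the statement. Let $\Omega_n$ be the event that the solution exists on $[0,n]$. On $\Omega_n$, the function $f(n)$ belongs to $\G$ and is independent of the later increments of $W$.

Use the parameters $(\kappa_n,N)$ on $[n,n+1)$, and condition on the past up to time $n$. By Theorem \ref{thm-main}, the conditional probability that the solution fails to exist on $[n,n+1]$ tends to $0$ as $N\to\infty$, almost surely on $\Omega_n$. By dominated convergence, there is a deterministic $N_n$ such that
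$$\P(\Omega_n\setminus\Omega_{n+1})\le2^{-n-1}\epsilon.$$
Summing over $n$ gives $\P(\bigcap_n\Omega_n)\ge1-\epsilon$. Uniqueness follows from Lemma \ref{lem-local}.

If $\gamma=1$, first choose $\kappa_n$ so large that the part of $\Omega_n$ on which $f(n)$ violates \eqref{H} has probability at most $2^{-n-2}\epsilon$. Then choose $N_n$ as above on the rest of $\Omega_n$.
\end{proof}

\subsection{Further discussions}

Our results have two limitations. The first concerns hard spheres. On the whole space, \eqref{DBE} is invariant under
$$f\mapsto\lambda^{-1-\gamma}f(\lambda^2t,\lambda x,v/\lambda),$$
and this map multiplies the energy by $\lambda^{1-\gamma}$. So the energy is subcritical for $\gamma<1$ and critical for $\gamma=1$, which explains the two cases in \eqref{H}. The condition \eqref{H} enters only through Lemma \ref{lem-density}. A positive answer to the next question would thus extend Theorems \ref{thm-main} and \ref{thm-global} to hard spheres with arbitrarily weak noise.

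\begin{problem}
For $\gamma=1$, is \eqref{DBE} globally well posed in $\G$ for every $\kappa>0$?
\end{problem}

The second limitation concerns the time horizon. With $N$ constant in time we reach any prescribed finite time, but for the whole half line we need to update $N$. Removing this would require a stability theory near Maxwellians which is uniform in the noise.

\begin{problem}
For fixed $\kappa$ and $f_0$ satisfying \eqref{H}, does $\P(T_N=\infty)$ tend to $1$ as $N\to\infty$?
\end{problem}

We also stress that our bounds degenerate as $\kappa\to0$, and give no information on the regularity problem for \eqref{BE} itself.

\end{document}
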